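# Uniform Mordell–Lang for curves with linear dependence on the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a curve of genus $g\ge2$ over a number field, with Jacobian of Mordell–Weil rank $\rho$. We show that $C$ has $O\bigl(g(1+\rho/g)^4g^{3\rho/g^2}\bigr)$ rational points, with an absolute implied constant. If $\rho\le g^{3/2-\epsilon}$, it has only $O_\epsilon(g+\rho^2/g)$. The same bounds hold for the points of $C$ in any subgroup of rank $\rho$ of the Jacobian. The main ingredients are a Bessel-type form of Vojta's inequality for many points and an estimate for Green functions that is uniform in the genus.

## 1. Introduction

All curves in this paper are smooth, projective and geometrically irreducible, unless stated otherwise. Let $C$ be a curve of genus $g\ge2$ over a number field $F$, and let $\rho$ be the rank of $\mathrm{Jac}(C)(F)$. The set $C(F)$ is finite by Faltings [Fal83]. Dimitrov, Gao and Habegger [DGH21] answered a question of Mazur by proving $\#C(F)\le c^{1+\rho}$, where $c$ depends on $g$ and $[F:\mathbb Q]$.

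We study the joint dependence on $g$ and $\rho$. Put
$$u_g=\frac12\Bigl(\frac g{\sqrt{g^2-1}}-1\Bigr),\qquad \kappa(g)=\frac{(1+u_g)^{1+u_g}}{u_g^{\,u_g}}=1+\frac{\log g+O(1)}{2g^2}.$$

**Theorem 1.1.** *Let $\epsilon>0$. There are an absolute constant $c$ and a constant $c(\epsilon)$ such that every curve $C$ of genus $g\ge2$ over any number field $F$ satisfies*

1. $\#C(F)\le c(\epsilon)\,(g+\rho^2/g)$ *if $\rho\le g^{3/2-\epsilon}$;*
2. $\#C(F)\le c\,g\,(1+\rho/g)^4\,g^{3\rho/g^2}$;
3. $\#C(F)\le c(\epsilon)\,g\,(1+\rho/g)^{c(\epsilon)}\,\kappa(g)^{(1+\epsilon)\rho}$.

Bounds exponential in the rank go back to Vojta's proof [Voj91] of the Mordell Conjecture, combined with Mumford's gap principle [Mum65]. Alpöge [Alp18] lowered the base by using the Kabatiansky–Levenshtein bound for spherical codes [KL78]. Kühne [Küh21] removed the dependence on $[F:\mathbb Q]$ from [DGH21], and Yuan [Yua26] gave another proof.

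The strongest earlier bound known to us is that of Yu, Yuan and Zhou [YYZ26], who build on work of Looper, Silverman and Wilms [LSW] over function fields:
$$\#C(F)\le10^{13}g^8\min\Bigl\{1+\frac5{4\sqrt g},\,1+\frac{3\log g}g\Bigr\}^{\rho}.$$
Theorem 1.1 replaces $g^8$ by $g$ and lowers the base for every $g$, from $1+O(g^{-1}\log g)$ to $1+O(g^{-2}\log g)$. For instance, if $\rho=g^{5/4}$, the displayed bound is about $g^{3g^{1/4}}$, while ours is $O(g^{3/2})$. Our constants are effective, but we have not computed them.

Theorem 1.1 is a special case of a statement on groups of finite rank.

**Theorem 1.2.** *Let $C$ be a curve of genus $g\ge2$ over an algebraically closed field $k$ of characteristic $0$. Let $\alpha$ be a divisor class of degree $1$, and let $\Gamma\subseteq\mathrm{Jac}(C)(k)$ be a subgroup of rank at most $\rho$. Then the three bounds of Theorem 1.1 hold for $\#\bigl((C(k)-\alpha)\cap\Gamma\bigr)$.*

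On a hyperelliptic curve, the Weierstrass points and $\rho$ conjugate pairs give $2g+2+2\rho$ points. So the factor $g$ in Theorem 1.2 is optimal, and the first bound is within a factor $O_\epsilon(1+\rho/g)$ of the truth. We have not been able to remove this last factor; see Remark 8.1. For fixed $g$, our bounds remain exponential in $\rho$.

### 1.1. Points of comparable height

Let $C$ be defined over $\overline{\mathbb Q}$. We view its points as vectors in $\mathrm{Jac}(C)(\overline{\mathbb Q})\otimes\mathbb R$ with the Néron–Tate norm, and write $\cos(x,y)$ for the cosine of the angle between two points. Let $\Omega$ be the normalized self-intersection number of Zhang's admissible canonical bundle. Precise definitions are in §3.

Mumford's inequality says that $\cos(x,y)$ is at most about $1/g$ when $x\neq y$ have large and nearly equal heights. Proposition 7.1 extends this to all heights, after removing $O(g)$ points and adding a bounded positive semi-definite correction. Such a correction is harmless for the bounds on spherical codes that we need, which are those of Balla [Bal23] and of [KL78].

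### 1.2. A height inequality for many points

Points of very different heights are controlled by the following theorem.

**Theorem 1.3.** *There is an absolute constant $c_0$ with the following property. Let $2\le m\le g$, and let $x_1,\dots,x_m\in C(\overline{\mathbb Q})$ satisfy $|x_1|^2\ge g^{c_0m}\Omega$ and $|x_{i+1}|\ge g^{12}|x_i|$ for all $i<m$. Then*
$$\sum_{i\ne j}\cos^2(x_i,x_j)\le\frac{100\,m}g .$$

Vojta's inequality, applied to each pair, would give only about $m^2/g$.

To prove the theorem we first show that certain classes on $C^m$ are nef. This uses Faltings's product theorem [Fal91], with the refinement by which Evertse [Eve95] sharpened Roth's lemma. We then pass to heights with Yuan's arithmetic Siu inequality [Yua08], which was applied to Vojta's inequality in [Yua25] and [YYZ26].

### 1.3. General notation

The constants $c_0,c_1,\dots$ and those implied by $\ll$, $\asymp$ and $O(\cdot)$ are absolute, unless a subscript indicates otherwise. For a place $v$ of a number field $K$, the absolute value $|\cdot|_v$ extends the usual one on $\mathbb Q$, and $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Heights and arithmetic intersection numbers are divided by $[K:\mathbb Q]$.

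## 2. Green functions and the $\varphi$-invariant

Let $C$ have split semistable reduction over a number field $K$, and let $v$ be a place. Let $G_v$ be the admissible Green function [Zha93], with the sign for which it tends to $+\infty$ on the diagonal. It defines the admissible metric on the canonical bundle $\omega$ by
$$\log\|dz\|_v(x)=\lim_{y\to x}\bigl(G_v(x,y)+\log|z(y)|_v\bigr),$$
where $z$ is a coordinate vanishing at $x$. Let $\varphi_v$ be Zhang's invariant [Zha10, Theorem 1.3.1].

To each $x\in C(K)$ we attach an analytic disc $U_x=\{|z|_v<1\}$ centered at $x$. For finite $v$ it is the residue disc on the minimal regular model. For infinite $v$ it is defined in §2.2.

**Proposition 2.1.** *There are vectors $u$ and $p_x$, for $x\in C(K)$, in a real inner product space such that*

1. $G_v(x,y)\ge\langle p_x,p_y\rangle-\varphi_v/(40g^2)$ *for $x\ne y$;*
2. $|p_x|^2\le\langle p_x,u\rangle+c_1\varphi_v/g$ *and* $|u|^2\le c_1\varphi_v$;
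3. $\log\|dz\|_v(x)\le|p_x|^2$ *for the coordinate $z$ of $U_x$.*

Note that (2) implies $|p_x|^2\le2c_1\varphi_v$.

### 2.1. Finite places

Let $\ell$ be the total length of the reduction graph. Let $\mu$ be its admissible measure, $\zeta$ its canonical divisor and $g_\mu$ its Green function. Write $\bar x$ for the image of $x$ in the graph. Then $G_v(x,y)$ is the sum of $g_\mu(\bar x,\bar y)$ and a non-negative intersection number.

The kernel $g_\mu$ is positive semi-definite. With the inner product it defines, take $p_x=\delta_{\bar x}$ and $u=-\zeta$. Then (1) and (3) hold.

By [Zha93, Theorem 3.2], $g_\mu(a,a)+g_\mu(\zeta,a)$ is a constant $\tau$. Integrating against $\mu$ shows that $\tau\ge0$. The definition
$$4\varphi_v=-\ell+\int g_\mu(a,a)\,d\bigl((10g+2)\mu-\zeta\bigr)(a)$$
now reads $4\varphi_v+\ell=(8g+4)\tau+|u|^2$. Cinkir [Cin11, Theorem 2.11] proved that $\varphi_v\ge3\ell/88$. This gives (2).

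### 2.2. Infinite places

Let $X$ be the Riemann surface at $v$. We drop the index $v$. For a holomorphic form $\eta$ put $|\eta|^2=\frac i2\eta\wedge\bar\eta$. Choose an orthonormal basis $\eta_1,\dots,\eta_g$, and put $\nu_{jk}=\frac i2\eta_j\wedge\bar\eta_k$ and $\mu=\frac1g\sum_j\nu_{jj}$. We normalize $dd^c\log|z|=\delta_0$, so that $dd^cG(x,\cdot)=\mu-\delta_x$.

Write $G\nu$ for the potential of a measure $\nu$. The pairing $\langle\nu,\nu'\rangle=\iint G\,d\nu\,d\bar\nu'$ on measures of finite energy is positive semi-definite. With $\mathcal E(f)=\frac1{2\pi}\int|\nabla f|^2$ we have $\|\nu\|^2=\mathcal E(G\nu)$. If $\nu$ is a probability measure, then
$$\Bigl|\int f\,d(\nu-\mu)\Bigr|^2\le\mathcal E(f)\,\|\nu\|^2.\tag{2.1}$$
By Wilms [Wil26, Lemma 2.2 and Theorem 1.1],
$$\varphi=2\sum_{j,k}\|\nu_{jk}\|^2\ge g/4.\tag{2.2}$$

Suppose that forms $\eta_t$ of norm $1$ and a measure $dt$ satisfy $\int|\langle\eta,\eta_t\rangle|^2dt\le\langle\eta,\eta\rangle$ for all holomorphic $\eta$. Then
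$$\int\bigl\||\eta_t|^2\bigr\|^2dt\le\varphi/2.\tag{2.3}$$
Indeed, if $\eta_t=\sum a_j\eta_j$, the integrand is at most $\sum_k\|\sum_ja_j\nu_{jk}\|^2$ by Cauchy–Schwarz. This is a positive semi-definite Hermitian form in $a$ of trace $\varphi/2$.

**Necks and discs.** We apply the collar theorem [Bus92, Theorems 4.1.1 and 4.1.6] to the hyperbolic metric. There are at most $3g-3$ simple closed geodesics of length $l<1$, and they have disjoint collars. A collar has a conformal coordinate $w=s+i\theta$ with $\theta\in\mathbb R/2\pi\mathbb Z$. The circle $\gamma_s=\{\operatorname{Re}w=s\}$ has length $l/\cos(ls/2\pi)$, and the boundary circles have length at least $2$.

The *neck* $e$ of the collar is the part $|s|\le\ell_e$ where this length is at most $1$. Then $\ell_e\le\pi^2/l$, and the collar contains $\{|s|<\ell_e+\pi\}$. Outside the necks the injectivity radius exceeds $1/3$. Put $\ell=\sum_e\ell_e$.

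Let $\sigma$ be the metric that is flat of circumference $1$ on the necks and hyperbolic elsewhere. Its area is $O(g+\ell)$. On each collar it is the maximum of these two metrics, so the logarithm of its density is subharmonic.

If $x$ lies in a neck, let $U_x$ be given by $z=w-w(x)$ and $|z|<1$. Otherwise let $U_x$ be the hyperbolic disc of radius $1/3$ about $x$. In both cases $\sigma\asymp|dz|^2$ at $x$. Moreover, $U_x$ meets at most one neck, and the set of $s$ for which it meets $\gamma_s$ there has measure $O(1)$.

By the mean value inequality, a form $f\,dz$ of norm $1$ has $|f|\le1$ on $|z|\le1/2$. Hence the density of $g\mu$ is at most $1$ there.

**Regularization.** Put
$$r(x)=\lim_{y\to x}\bigl(G(x,y)+\log\operatorname{dist}_\sigma(x,y)\bigr),\qquad\tau=\int r\,d\mu .$$
The function $r$ is continuous, and $dd^cr=\zeta-(2g-2)\mu$, where $\zeta\ge0$ is minus the normalized curvature measure of $\sigma$. So $\zeta$ has mass $2g-2$ and $r=\tau-G\zeta$.

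Let $\nu_x$ be the uniform probability measure on the circle $|z|=t$ in $U_x$, where $t=1/30$. Then
$$G\nu_x=G(x,\cdot)-\log^+(t/|z|)+a_x,\qquad a_x=\int\log^+(t/|z|)\,d\mu\in[0,2t^2/g].$$
Therefore
$$\langle\nu_x,\nu_y\rangle\le G(x,y)+a_x+a_y,\qquad\|\nu_x\|^2=\log\|dz\|(x)-\log t+2a_x=r(x)+O(1).\tag{2.4}$$

Take $p_x=\nu_x$ and $u=-\zeta$. Parts (1) and (3) of Proposition 2.1 follow from (2.2) and (2.4). Since $\zeta\ge0$, Jensen's formula gives $r(x)\le\int r\,d\nu_x+(2g-2)a_x$. Also $r\ge-O(1)$ by (2.4). Thus
$$|p_x|^2\le\langle p_x,u\rangle+\tau+O(1),\qquad|u|^2=\int(\tau-r)\,d\zeta\le(2g-2)(\tau+O(1)).$$
To prove (2), it remains to show that $g\tau\le O(\varphi)$.

### 2.3. Bounding $\tau$

**Lemma 2.2.** *We have $g\tau\le O(\varphi+\ell)$.*

*Proof.* Fix $x$, and let $b\in(0,1]$ be the density of $g\mu$ at $x$ in the coordinate $z$. Let $\eta_x$ be the form of norm $1$ such that $(\eta/dz)(x)=\sqrt b\,\langle\eta,\eta_x\rangle$ for all $\eta$. Let $h$ be a harmonic function on $X\setminus\{x\}$ such that $h-1/(2z)$ is harmonic on $U_x$.

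Take a fixed cut-off function $\chi$, supported in $U_x$ and equal to $1$ on $|z|\le3/4$. The Laplacian of $h-\chi/(2z)$ is bounded, is supported in $U_x$ and has integral $0$. By the Poincaré inequality on the disc, $h-\chi/(2z)$ has energy $O(1)$. After adding a constant to $h$, we therefore have $h-1/(2z)=O(1)$ on $|z|\le1/2$. By the maximum principle, $h=O(1)$ outside $\{|z|<t\}$.

The form $\bar\partial h$ is antiholomorphic on $X$. Stokes's theorem, applied to $h\eta$ for holomorphic $\eta$, identifies it as $-\frac\pi2\sqrt b\,\bar\eta_x$. Hence
$$\vartheta=\frac{h\,\eta_x}{\sqrt b}-\mathbf 1_{|z|<t}\frac{dz}{2z}\qquad\text{satisfies}\qquad d\vartheta=\pi i\,(\nu_x-|\eta_x|^2)$$
as a current. The poles of the two terms cancel, so the bounds for $h$ show that $\vartheta$ has $L^2$-norm $O(b^{-1/2})$. It follows that $\|\nu_x-|\eta_x|^2\|^2\ll1/b$. By (2.4),
$$r(x)\le2\bigl\||\eta_x|^2\bigr\|^2+O(1/b).$$

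Integrate against $g\mu$. The first term contributes at most $\varphi$, by (2.3). The second contributes $O(\operatorname{area}\sigma)=O(g+\ell)$. We conclude by (2.2). ∎

**Lemma 2.3.** *We have $\ell\ll\varphi+|\tau|$.*

*Proof.* For a neck $e$ and $|s|\le\ell_e$, write $m_s(f)$ for the mean of $\partial f/\partial s$ over $\gamma_s$. By Cauchy–Schwarz,
$$\sum_e\int|m_s(f)|^2ds\le\mathcal E(f).\tag{2.5}$$
Put $h_s(y)=m_s(G(\cdot,y))$. This function is harmonic off $\gamma_s$ and jumps by $1$ across it. Its differential extends to a real harmonic form $\alpha$ on $X$. Up to sign, $\alpha$ is Poincaré dual to $\gamma_s$, so it does not depend on $s$.

*Separating necks.* Here $\alpha=0$, so $h_s$ is constant on each side of $\gamma_s$. Both sides have positive genus. So there is a non-zero real harmonic form $\beta$ that is exact, say $\beta=d\psi$, to the right of $\gamma_{-\ell_e}$.

Let $E(s)$ be the integral of $|\beta|^2$ to the right of $\gamma_s$. Green's formula gives $\int_{\gamma_s}\partial_s\psi\,d\theta=0$ and $E(s)=-\int_{\gamma_s}\psi\,\partial_s\psi\,d\theta$. Wirtinger's inequality then yields $E(s)\le-E'(s)/2$.

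Thus for $|s|\le\ell_e-1$, the holomorphic form $\beta+i{*\beta}$ has at least $3/4$ of its mass to the left of $\gamma_s$. By symmetry, another form has at least $3/4$ of its mass to the right. So the matrix with entries $\int h_s\,d\nu_{jk}=m_s(G\nu_{jk})$ has operator norm at least $1/4$. By (2.2) and (2.5), the separating necks contribute $O(\varphi+g)$ to $\ell$.

*Non-separating necks.* Put $\eta_e=\alpha+i{*\alpha}$ and $A_e=\int|\eta_e|^2>0$, and let $\nu_e=|\eta_e|^2/A_e$. The function $f_s=\exp(2\pi ih_s)$ is smooth on $X$ and depends on $s$ only through a constant of modulus $1$. We have $\mathcal E(f_s)=2\pi A_e$. Since $d(f_s{*\alpha})=2\pi if_s|\eta_e|^2$, we also have $\int f_s\,d\nu_e=0$.

Consider first the necks with $|\int f_s\,d\mu|\ge1/2$. For these, (2.1) gives $A_e\|\nu_e\|^2\ge1/(8\pi)$. Every holomorphic $\eta$ satisfies
$$\frac{\ell_e}\pi|\langle\eta,\eta_e\rangle|^2=\frac{\ell_e}\pi\Bigl|\int_{\gamma_0}\eta\Bigr|^2\le\int_e|\eta|^2 .$$
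So (2.3) gives $\sum_e\ell_eA_e\|\nu_e\|^2\le\pi\varphi/2$. These necks contribute $O(\varphi)$ to $\ell$.

For the remaining necks we have $\int|f_s-1|^2d\mu\ge1$. Hence $\int\min(h_s^2,1)\,d\mu\ge1/(4\pi^2)$ for all $s$. If $\gamma_s$ misses $U_y$, then $h_s(y)=m_s(G\nu_y)$. By (2.4) and (2.5),
$$\sum_e\int\min(h_s(y)^2,1)\,ds\le r(y)+O(1).$$
Integrating against $\mu$ shows that these necks contribute $O(|\tau|+1)$. ∎

We can now finish the proof of Proposition 2.1. We may assume $\tau>0$. The two lemmas give $g\tau\ll\varphi+\tau$, which suffices once $g$ exceeds an absolute constant. For bounded $g$ we use [YYZ26, Theorem 1.13], which gives $\varphi\ge10^{-7}g^{-5/3}/l$ for the length $l$ of the shortest closed geodesic. Then $\ell\ll\varphi$, and Lemma 2.2 suffices. ∎

## 3. Setup for the height inequality

Let $C$ be a curve over $\overline{\mathbb Q}$ with Jacobian $J$. Fix a class $\xi$ with $(2g-2)\xi=\omega$. We work over a number field $K$ as in §2, enlarged whenever necessary.

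Let $\mathcal L$ be the symmetric line bundle $\Theta+[-1]^*\Theta$ on $J$, with its canonical adelic metric. Let $|\cdot|^2$ be its Néron–Tate height. We identify $x\in C(\overline{\mathbb Q})$ with the vector $x-\xi$, and we put $\Omega=\omega_a^2$.

The Hodge index theorem and the adjunction formula [Zha93, §§4–5] give, for $x\ne y$,
$$\sum_vw_vG_v(x,y)=\frac{|x|^2+|y|^2}{2g}-\langle x,y\rangle-\frac\Omega{4g(g-1)},\qquad h_\omega(x)=\frac{g-1}g|x|^2+\frac\Omega{4g(g-1)}.\tag{3.1}$$
By [Wil22, Theorem 1.2], $\Omega\ge\frac{g-1}{2g+1}\sum_vw_v\varphi_v$. Together with (2.2), this yields
$$\sum_vw_v\varphi_v\le5\Omega,\qquad\Omega\ge g/20.\tag{3.2}$$

The pull-back $\Lambda$ of $\mathcal L$ to $C$ has degree $2g$ and arithmetic self-intersection $g\Omega/(g-1)\le2\Omega$. By Zhang's inequality of successive minima [Zha95, Theorem 1.10], there is a point $y_0\in C(\overline{\mathbb Q})$ with $|y_0|^2\le\Omega$.

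### 3.1. Line bundles on $C^m$

For $b\in\mathbb Z^m$, let $L(bb^{\mathsf T})$ be the pull-back of $\mathcal L$ under $x\mapsto\sum b_i(x_i-\xi)$. By the theorem of the cube, this extends linearly to an adelic $\mathbb Q$-line bundle $L(R)$ for every rational symmetric matrix $R$. For real $R$ we obtain a numerical class.

The height of $x\in C^m(\overline{\mathbb Q})$ with respect to $L(R)$ is $\sum R_{ij}\langle x_i,x_j\rangle$. If $R\ge0$, then $L(R)$ is nef, both geometrically and arithmetically.

At an infinite place, the curvature of $L(R)$ is $\sqrt{-1}\sum_{i,j,k}R_{ij}\,\eta_k(x_i)\wedge\bar\eta_k(x_j)$. Expand its top power as a determinant and integrate cycle by cycle. This gives the geometric degree
$$L(R)^m=m!\,(2g)^m{\det}_gR,\qquad{\det}_gR=\sum_{\pi\in\mathfrak S_m}\operatorname{sgn}(\pi)\,g^{\operatorname{cyc}(\pi)-m}\prod_iR_{i\pi(i)},\tag{3.3}$$
where $\operatorname{cyc}(\pi)$ counts the cycles of $\pi$, fixed points included.

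Given weights $d_1,\dots,d_m>0$, put $D=\operatorname{diag}(d_i)$, $d=\sum d_i$ and $H=L(D)$.

### 3.2. A Liouville inequality

For a non-zero section $s$, put $h(s)=\sum_vw_v\log\|s\|_{v,\sup}$. Call $k\in\mathbb Z_{\ge0}^m$ a *leading exponent* of $s$ at $x$ if it is minimal, componentwise, among the exponents in the Taylor series of $s$ at $x$. Put $|k|=\sum k_i$.

**Lemma 3.1.** *Let $R$ be rational with $-\lambda D\le R\le\lambda D$, and let $n$ be sufficiently divisible. If $k$ is a leading exponent at $x\in C^m(K)$ of a section $s$ of $nL(R)$, then*
$$n\sum R_{ij}\langle x_i,x_j\rangle+\sum k_i|x_i|^2\ge-h(s)-O\bigl((|k|+n\lambda d)\Omega\bigr).$$

*Proof.* The coefficient of $z^k$ is a well-defined non-zero element $s_k$ of the fiber at $x$ of $nL(R)+\sum k_i\,\mathrm{pr}_i^*\omega$. We estimate it on $\prod U_{x_i}$.

Let $v$ be finite. Up to a constant, $L(R)$ is isometric to a combination of pull-backs of $\omega$ and of the diagonal of $C^2$, with their admissible metrics [Yua26, §2]. On a product of residue discs the Green function of the graph is constant. So $nL(R)$ has a frame of constant norm there. Cauchy's inequality and Proposition 2.1 give
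$$\log\|s_k\|_v\le\log\|s\|_{v,\sup}+2c_1|k|\varphi_v .$$

Let $v$ be infinite, and let $u_i=(\int_{x_i}\eta_j)_j$, a function on $U_{x_i}$ with values in $\mathbb C^g$. By the curvature formula, $nL(R)$ has a frame of norm $\exp(-\pi n\sum R_{ij}\langle u_i,u_j\rangle)$. On $|z_i|\le1/2$ we have $|u_i|\le1/2$. So Cauchy's inequality gives the same estimate with the extra term $|k|\log2+n\lambda d$.

Sum over $v$, and use (3.1) and (3.2). ∎

## 4. Intersection theory and heights on $C^m$

### 4.1. A criterion for nefness

For a real symmetric $m\times m$ matrix $Q$ and $S\subseteq\{1,\dots,m\}$, let $Q_S$ be the principal submatrix and put $p_S(t)=\det_g(Q_S+tI)$. We call $Q$ *$B$-positive* if its operator norm is at most $B$ and
$$p_S(t)>0,\qquad p_S'(t)\le B\,p_S(t)\qquad\text{for all }S\text{ and all }t\ge0.$$

In this subsection we assume $B\ge\max(g,m)$ and $d_i/d_{i+1}\ge B^{12}$ for all $i<m$.

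**Proposition 4.1.** *If $Q$ is $B$-positive and $R=D^{1/2}QD^{1/2}$, then $L(R)$ is nef.*

We need a form of the product theorem. Put $\sigma=1/(4B)$.

**Lemma 4.2.** *Let $m\geq 2$, and let $E$ be an effective $\mathbb Q$-divisor on $C^m$ such that $2BH-E$ is ample. Let $Y\subset C^m$ be an integral, possibly singular, curve on which no projection is constant. Then $(E+\sigma H)\cdot Y\ge0$.*

*Proof.* Fix $o\in C$, and put $U=C\setminus\{o\}$ and $F_i=\mathrm{pr}_i^*(o)$. Then $H\equiv\sum2gd_iF_i$. We may multiply $E$ and all $d_i$ by a large and divisible integer. Then there are integers $e_i\le5gBd_i$ such that $\sum e_iF_i-E$ is very ample. So some regular function $f$ on $U^m$ satisfies
$$\operatorname{div}f+\sum e_iF_i=E+E',$$
with $E'$ effective and $Y\not\subset E'$.

By Riemann–Roch, there is a non-zero vector field $\partial$ on $U$ with a pole of order less than $3g$ at $o$. Write $\partial^k=\partial_1^{k_1}\cdots\partial_m^{k_m}$, and call $\sum k_i/d_i$ the weight of $k$.

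Suppose that $\partial^kf|_Y\ne0$ for some $k$ of weight at most $\sigma$, and take $k$ minimal. The $k$-th derivatives of local equations of $E$ then define a non-zero section of $E+\sum k_i\,\mathrm{pr}_i^*\omega$ on $Y$. As $k_i\le\sigma d_i$, the lemma follows.

Suppose there is no such $k$. Let $Z_\tau$ be the common zero locus of the $\partial^kf$ of weight at most $\tau$. Choose nested irreducible components of
$$Z_0\supseteq Z_{\sigma/m}\supseteq\dots\supseteq Z_\sigma$$
that contain $Y\cap U^m$. Two consecutive ones coincide. So some component $Z$ of some $Z_\tau$ lies in $Z_{\tau+\sigma/m}$.

Let $c\ge1$ be the codimension of $Z$. In the local ring at its generic point, let $I$ be the ideal generated by the derivatives of weight at most $\tau$, and let $N$ be its colength. Call $T\subseteq\{1,\dots,m\}$ a *basis* if $Z\to C^T$ is dominant and generically finite.

If $T$ is a basis, the $\partial_i$ with $i\notin T$ are generically transversal to $Z$. The operators $\partial^k(\cdot)|_Z$, with $k$ supported outside $T$ and of weight at most $\sigma/m$, annihilate $I$. Imposing their vanishing one at a time, in order of increasing $|k|$, gives a strictly decreasing chain of ideals containing $I$. Thus
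$$N\ge\prod_{i\notin T}(\sigma d_i/m^2).$$

The generators of $I$ are sections of a nef divisor $\sum e_i'F_i$ with $e_i'\le8gBd_i$. Cut successively by $c$ general linear combinations of them, each time discarding the components that do not contain $Z$. In the end $\overline Z$ occurs with multiplicity at least $N$; compare [Fal91, Proposition 2.3]. Intersecting with $\prod_{i\in T'}F_i$, for any basis $T'$, gives
$$N\le c!\prod_{i\notin T'}(8gBd_i).$$
Hence
$$\prod_{i\in T'}d_i\Big/\prod_{i\in T}d_i\le(32B^6)^c\le B^{11c}.\tag{4.1}$$

Let $e[a,b]$ be the dimension of the projection of $Z$ to the factors $a,\dots,b$. Choose $T'$ greedily starting from the index $1$, and $T$ greedily starting from the index $m$. The left side of (4.1) is then
$$\prod_{j<m}(d_j/d_{j+1})^{\,e[1,j]+e[j+1,m]-\dim Z}.$$
All exponents are non-negative. If $j+1\notin T'$, then $e[1,j]=e[1,j+1]$. By submodularity of the transcendence degree, the exponent is then at least $e[j+1,j+1]=1$. Since $1\in T'$, there are $c$ such $j$. So the product is at least $B^{12c}$, which contradicts (4.1). ∎

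*Proof of Proposition 4.1.* We use induction on $m$, the case $m=1$ being clear. Put $L_t=L(R)+tH$, and let $t_0\in[0,B]$ be minimal such that $L_{t_0}$ is nef. Suppose $t_0>0$.

By (3.3) and $B$-positivity, $L_{t_0}^m>2\sigma m\,L_{t_0}^{m-1}H$. Siu's criterion [Laz04, Theorem 2.2.15] shows that $L_{t_0-2\sigma}$ is big. Write it numerically as the sum of an effective $\mathbb Q$-divisor $E$ and an ample class. Then $2BH-E$ is ample.

Put $t=\max(0,t_0-\sigma)$. By Lemma 4.2, $L_t$ has non-negative degree on every curve on which no projection is constant. By induction the same holds for all other curves. So $L_t$ is nef, which contradicts the choice of $t_0$. ∎

### 4.2. From ampleness to a lower bound for heights

**Proposition 4.3.** *Let $0<\delta\le1\le\lambda$. Suppose that $-\lambda D<R<\lambda D$ and that $L(R)-\delta H$ is ample on $C^m$. Then every $x\in C^m(\overline{\mathbb Q})$ satisfies*
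$$\sum R_{ij}\langle x_i,x_j\rangle\ge-\delta\sum d_i|x_i|^2-O\bigl(m(4g\lambda/\delta)^{m+1}d\,\Omega\bigr).$$

*Proof.* By continuity we may assume that $R$, $D$, $\delta$ and $\lambda$ are rational. Let $L=L(R)$, let $n$ be large and divisible, and put $V=\prod_i(nd_i)$. Then
$$N:=h^0(nL)\le h^0(2n\lambda H)\le(4g\lambda)^mV.$$

*A basis of small total height.* Put $A=L+\lambda H$ and $A'=\lambda H$. These two bundles and $2\lambda H-A$ are arithmetically nef. Hence
$$A^mA'\le2^m\lambda^{m+1}H^{m+1},\qquad H^{m+1}=\tfrac12(m+1)!\,(2g)^{m-1}\Lambda^2\,d\prod_id_i .$$
For ample Hermitian line bundles on a model, [Yua08, Theorem 2.2] states that
$$\frac{\chi_{\sup}(n(A-A'))}{[K:\mathbb Q]}\ge\frac{A^{m+1}-(m+1)A^mA'}{(m+1)!}\,n^{m+1}+o(n^{m+1}).$$
Here $\chi_{\sup}$ is the logarithm of the ratio between the volume of the unit ball and the covolume of the lattice of sections. Apply this to models that approximate the metrics of $A$ and $A'$ closely enough. Minkowski's second theorem then yields a $K$-basis $s_1,\dots,s_N$ of $H^0(nL)$ with
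$$\sum_jh(s_j)\le(m+1)\lambda(4g\lambda)^mV\cdot nd\,\Omega.\tag{4.2}$$

*No section is very small.* Apply Lemma 3.1 at $(y_0,\dots,y_0)$ to the lexicographically first exponent $k$ of $s_j$. It is found by successively dividing out a fiber and restricting to it, so $k_i\le2gn\lambda d_i$. We get
$$h(s_j)\ge-O(g\lambda\,nd\,\Omega)\qquad\text{for all }j.\tag{4.3}$$

*Many sections vanish to low order at $x$.* The bundle $n(L-\delta H)$ is globally generated, and $n\delta H$ is an exterior product of bundles of degrees $2gn\delta d_i$. So the Taylor coefficients at $x$ with $k_i<n\delta d_i$ for all $i$ can be prescribed arbitrarily. Therefore at least $\delta^mV$ of the $s_j$ have a leading exponent in this box.

By (4.2) and (4.3), one of these sections has
$$h(s_j)\le O\bigl(m(4g\lambda/\delta)^{m+1}nd\,\Omega\bigr).$$
Apply Lemma 3.1 to it at $x$, and divide by $n$. ∎

## 5. Proof of Theorem 1.3

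**Proposition 5.1.** *Let $B\ge\max(g,m)$ and let $Q$ be $B$-positive. If $|x_1|^2\ge B^{c_2m}\Omega$ and $|x_{i+1}|\ge B^6|x_i|$ for all $i<m$, then*
$$\sum_{i,j}Q_{ij}\cos(x_i,x_j)\ge-1.$$

*Proof.* Take $d_i=|x_i|^{-2}$. By Proposition 4.1, the class attached to $R=D^{1/2}QD^{1/2}$ is nef. Apply Proposition 4.3 to $R+2\delta D$, with $\delta=1/(4m)$ and $\lambda=2B$. It bounds our sum from below by
$$-\tfrac34-O\bigl(m^2(32B^3)^{m+1}B^{-c_2m}\bigr).$$
This is at least $-1$ for a suitable absolute constant $c_2$. ∎

*Proof of Theorem 1.3.* Put $r_i^2=\sum_{j\ne i}\cos^2(x_i,x_j)$ and $r^2=\frac1m\sum r_i^2$. We may assume $r>0$. Define
$$Q_{ii}=1+\frac{r_i^2}{r^2},\qquad Q_{ij}=-\frac{\sqrt g}{4r}\cos(x_i,x_j)\quad(i\ne j).$$
We claim that $Q$ is $2g$-positive. Its norm is at most $m+1+\sqrt{gm}/4\le2g$.

Fix $t\ge0$. Put $a_i=Q_{ii}+t$ and $q_S=p_S(t)/\prod_{i\in S}a_i$. Let $E$ have zero diagonal and off-diagonal entries $|Q_{ij}|/\sqrt{a_ia_j}$. Each row of $E$ has squared norm at most $g/16$. Since $m\le g$, we get $\|E\|\le g/4$. Hence $(E^l)_{ii}\le g^{l-1}4^{-l}$ for $l\ge2$.

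We show by induction on $\#S$ that $q_S\ge q_{S\setminus i}/2>0$ for $i\in S$. Expand (3.3) according to the cycle containing $i$. A cycle of length $l\ge2$ has weight $g^{1-l}$. By induction, the factor coming from the remaining indices is at most $2^{l-1}q_{S\setminus i}$. Thus
$$q_S\ge q_{S\setminus i}\Bigl(1-\sum_{l\ge2}2^{l-1}g^{1-l}(E^l)_{ii}\Bigr)\ge\tfrac34\,q_{S\setminus i}.$$
It follows that $p_S'=\sum_{i\in S}p_{S\setminus i}\le2m\,p_S$, which proves the claim.

Since $2g\le g^2$, Proposition 5.1 applies if we take $c_0=2c_2$. It gives $2m-\frac14\sqrt g\,mr\ge-1$. So $r^2\le100/g$. ∎

For large ranks we need a variant with $m>g$. It uses the following result of Marcus, Spielman and Srivastava [MSS15, Theorem 4.1, Corollary 4.4 and Theorem 5.1]. Let $v_i$ be independent, finitely supported random vectors with $\sum\mathbb E\,v_iv_i^*=I$ and $\mathbb E|v_i|^2\le\epsilon$. Then the polynomial $\mathbb E\det(tI-\sum v_iv_i^*)$ has only real roots, and they are at most $(1+\sqrt\epsilon)^2$. The roots are real even without the two hypotheses.

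The bound persists if $\sum\mathbb E\,v_iv_i^*\le I$. Indeed, we can complete the sum with short deterministic vectors, and adding such a vector $v$ does not decrease the largest root. To see this, add $\sqrt s\,v$ instead. The polynomial is affine in $s$. Its largest root is continuous in $s$ and tends to infinity. If it first dropped and then returned to its initial value, that value would be a root for every $s$, a contradiction.

The connection between [MSS15] and $\det_g$ appears in [LR20].

**Corollary 5.2.** *Let $m=10^4n$ and $B=20(g+m)$. Points $x_1,\dots,x_m$ as in Proposition 5.1 span a space of dimension greater than $n$.*

*Proof.* Suppose that $\Phi=(\cos(x_i,x_j))$ has rank at most $n$. Let $A$ be the orthogonal projection onto its image, with columns $a_i$. Let $S_0=\{i:A_{ii}\le1/100\}$. As $\operatorname{tr}A\le n$, the complement of $S_0$ has at most $m/100$ elements.

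For $i\in S\subseteq S_0$, let $v_i=a_i\otimes e_i$, where the $e_i$ are independent and uniformly distributed on the standard basis of $\mathbb R^g$. The expected characteristic polynomial of the Gram matrix of the $v_i$ is $\det_g(tI-A_S)$. We have $\sum\mathbb E\,v_iv_i^*\le I/g$. So the roots of this polynomial are real and at most $(g^{-1/2}+1/10)^2<0.66$. Hence $Q=\frac34I-A_{S_0}$ is $B$-positive.

The matrix $(A_{ij}\Phi_{ij})$ is positive semi-definite. Its row sums are $1$, because $A\Phi=\Phi$. So its entries in $S_0\times S_0$ sum to at least $0.98m$. Then $\sum_{i,j\in S_0}Q_{ij}\Phi_{ij}\le-0.23m$, which contradicts Proposition 5.1. ∎

## 6. Preparation for counting

Let $n\ge3$, $s>0$ and $b\ge1$. Suppose that unit vectors $e_1,\dots,e_N\in\mathbb R^n$ and vectors $q_1,\dots,q_N$ in some inner product space satisfy
$$1+|q_i|^2\le b,\qquad\langle e_i,e_j\rangle+\langle q_i,q_j\rangle\le s\quad(i\ne j).$$
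The next two lemmas adapt arguments of [Bal23] and [KL78], respectively, to allow for the $q_i$.

**Lemma 6.1.** *If $sN^{2/3}\le1$, then $\sum_{i,j}\langle e_i,e_j\rangle^2\ll_bN$. If $sn^{2/3}\le1/6$, then $N\ll_bn$.*

*Proof.* Let $\Phi$ and $\Phi'$ be the Gram matrices of the $e_i$ and of the $q_i$. Put $T=s\mathbf 1+bI$, where $\mathbf 1$ is the matrix of ones. The matrix $M=T-\Phi-\Phi'$ has non-negative entries, so $\operatorname{tr}M^3\ge0$. Since also $M\le T$, its Schatten $3$-norm satisfies $\|M\|_3^3\le2\|T\|_3^3$. Therefore
$$\|\Phi\|_3\le\|\Phi+\Phi'\|_3\le3\|T\|_3\le3(sN+bN^{1/3}).$$
Both claims follow from Hölder's inequality, which gives $\operatorname{tr}\Phi^2\le N^{1/3}\|\Phi\|_3^2$ and $N=\operatorname{tr}\Phi\le n^{2/3}\|\Phi\|_3$. ∎

Put $\psi(u)=\sqrt{1-(1+2u)^{-2}}$. This function is increasing, and $\psi(u_g)=1/g$.

**Lemma 6.2.** *Let $j,l\ge1$ be integers, and put $k=j+l-1$ and $\lambda=\frac l{l+1}\psi(j/n)$. If $\lambda>s$, then*
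$$N\le\frac b{\lambda-s}\binom{n+k}k.$$

*Proof.* Let $P_i$ be the orthonormal Gegenbauer polynomials of the sphere $S^{n-1}$. They satisfy $tP_i=\alpha_{i+1}P_{i+1}+\alpha_iP_{i-1}$, where
$$\alpha_i^2=\frac{i(i+n-3)}{(2i+n-2)(2i+n-4)}\ge\frac{i(i+n)}{(2i+n)^2}=\frac{\psi(i/n)^2}4 .$$
Let $\lambda'$ be the largest eigenvalue of this Jacobi matrix on the indices $0,\dots,k$. Let $(f_i)$ be a non-negative unit eigenvector for it. Testing with a constant vector on the last $l+1$ indices shows that $\lambda'\ge\lambda$.

For $f=\sum f_iP_i$ we have
$$(t-s)f=(\lambda'-s)f+\alpha_{k+1}f_kP_{k+1}.$$
So $f^2$ and $(t-s)f^2$ are positive definite functions on the sphere, and the latter has mean $\lambda'-s$. With $t_{ab}=\langle e_a,e_b\rangle$ we obtain
$$N^2(\lambda-s)\le\sum f(t_{ab})^2(t_{ab}-s)\le\sum f(t_{ab})^2\bigl(t_{ab}+\langle q_a,q_b\rangle-s\bigr).$$
The off-diagonal terms on the right are non-positive, so the right side is at most $Nbf(1)^2$. Finally, $f(1)^2\le\sum_{i\le k}P_i(1)^2\le\binom{n+k}k$. ∎

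## 7. Néron–Tate angles between points on a curve

Let $\Sigma\subset C(\overline{\mathbb Q})$ be a finite set that spans a space of dimension at most $n$, where $n\ge3$.

**Proposition 7.1.** *After removing $O(g)$ points from $\Sigma$, we obtain a set $\Sigma'$ with the following properties. Every $x\in\Sigma'$ has $|x|^2>\Omega/(16g)$. There are vectors $q_x$ with $|q_x|\ll1$ such that*
$$\cos(x,y)+\langle q_x,q_y\rangle\le\frac1{2g}\Bigl(\frac{|x|}{|y|}+\frac{|y|}{|x|}\Bigr)\qquad\text{for all distinct }x,y\in\Sigma'.$$

*Proof.* Form the orthogonal sum over all $v$, with weights $w_v$, of the spaces in Proposition 2.1. By (3.1) and (3.2), there is an absolute $c\ge1$ such that
$$\langle x,y\rangle+\langle p_x,p_y\rangle\le\frac{|x|^2+|y|^2}{2g}-\frac\Omega{8g^2}\quad(x\ne y),\tag{7.1}$$
$$|p_x|^2\le\langle p_x,u\rangle+c\Omega/g,\qquad|u|^2\le c\Omega.\tag{7.2}$$

Take $N$ points with $|x|^2\le h$, and put $T=\sum|p_x|^2$ and $p=\sum p_x$. Summing (7.1) over all ordered pairs gives
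$$|p|^2\le T+Nh+N(N-1)\Bigl(\frac hg-\frac\Omega{8g^2}\Bigr).$$
Summing (7.2) gives $2T\le|p|^2+c\Omega+2cN\Omega/g$. Hence
$$0\le T\le c\Omega+\frac{2cN\Omega}g+Nh+N(N-1)\Bigl(\frac hg-\frac\Omega{8g^2}\Bigr).\tag{7.3}$$
For $h=\Omega/(16g)$ this forces $N\ll g$. We remove these points.

Now let $h=2^j\Omega/(16g)$ with $j\ge1$. Consider the points with $h/2<|x|^2\le h$ and $|p_x|^2>100c|x|^2$. For any $N\le g$ of them, (7.3) gives $50cNh\le c\Omega+34cNh$, that is, $N\le g/2^j$. So there are at most $g/2^j$ such points. We remove them for every $j$, and put $q_x=p_x/|x|$. ∎

Thus §6 applies, with $b\ll1$ and $s=t/g$, to any subset of $\Sigma'$ whose norms differ by a factor of at most $t$. It remains to control how $\Sigma'$ is spread over different heights. For $j\ge0$ define the *window*
$$W_j=\Bigl\{x\in\Sigma':g^{j/4}\le|x|\sqrt{16g/\Omega}<g^{(j+1)/4}\Bigr\}.$$

**Proposition 7.2.**

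1. *The norms of the points of $\Sigma'$ lie in $O(n\log(g+n))$ dyadic intervals.*
2. *There is an absolute $c_3\ge100$ such that $\sum_j\min(\#W_j,g)\ll g+n$ whenever $n\le g^2/c_3$.*

*Proof.* (1) Take $m$ and $B$ as in Corollary 5.2. The points with $|x|^2<B^{c_2m}\Omega$ occupy $O(m\log B)$ dyadic intervals. Among the others, let $x_1$ have least norm. Let $x_{i+1}$ have least norm subject to $|x_{i+1}|\ge B^6|x_i|$. By the corollary, this process stops before $m$ points have been chosen.

(2) Let $m=\lfloor c_4n/g\rfloor+2$, with $c_4$ to be fixed below. If $c_3$ is large enough, then $m\le g$. Discard the first $O(m)$ windows, so that all remaining points satisfy $|x|^2\ge g^{c_0m}\Omega$. The discarded windows contribute $O(mg)$ to the sum.

Restrict $j$ to one residue class modulo $49$, and keep $\min(\#W_j,g)$ points of each window. Norms of points from different windows now differ by a factor of at least $g^{12}$. It suffices to show that fewer than $2mg$ points are left.

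If not, we can form $m$ groups of exactly $g$ points such that no window meets two groups. We sum $\cos^2(x,y)$ over all ordered pairs of these $mg$ points.

- Pairs from the same window contribute $O(mg)$, by Lemma 6.1 with $s=g^{-3/4}$.
- Pairs from the same group and different windows have $\cos^2\le100/g$, by Theorem 1.3 for two points. They contribute at most $100mg$.
- For pairs from different groups, average Theorem 1.3 over all choices of one point from each group. These pairs contribute at most $g^2\cdot100m/g$.

The total is at most $c_4mg$ for an absolute $c_4$. On the other hand, a Gram matrix of rank at most $n$ and trace $mg$ has squared Hilbert–Schmidt norm at least $(mg)^2/n$. So $mg\le c_4n$, which contradicts the choice of $m$. ∎

## 8. Proof of Theorems 1.1 and 1.2

Theorem 1.1 follows from Theorem 1.2 with $\Gamma=\mathrm{Jac}(C)(F)$ and $\alpha$ a rational point, if there is one.

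To prove Theorem 1.2, take a finite set $\Sigma$ of $N$ points with $\Sigma-\alpha\subseteq\Gamma$. Their differences generate a group of rank at most $\rho$. Spread out over a finitely generated $\overline{\mathbb Q}$-algebra, and specialize at a closed point where the curve is smooth and the points stay distinct. The rank does not increase. So we may assume $k=\overline{\mathbb Q}$, and §7 applies with $n=\rho+3$.

Let $0<\eta\le1$, and let $M_\eta$ be the largest size of a subset of $\Sigma'$ whose norms differ by a factor of at most $1+\eta$. Propositions 7.1 and 7.2 give
$$N\ll g+\eta^{-1}n\log(g+n)\,M_\eta,\tag{8.1}$$
$$N\ll(g+n)\bigl(1+\max_j\#W_j/g\bigr)\qquad\text{if }n\le g^2/c_3.\tag{8.2}$$
We may assume $\epsilon\le1/2$.

**A preliminary bound.** For $u\le2u_2$ we have
$$\frac{d\log\psi}{d\log u}=\frac1{2(1+u)(1+2u)}\ge\frac3{10}.$$
So $\psi((1+\epsilon)u_g)\ge(1+\epsilon/5)/g$. Apply Lemma 6.2 with
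$$j=\lceil(1+\epsilon)u_gn\rceil,\qquad l=\lceil20/\epsilon\rceil,\qquad\eta=\epsilon/20,\qquad s=(1+\eta)/g.$$
Then $\lambda-s\ge\epsilon/(20g)$. The function $(1+u)\log(1+u)-u\log u$ is increasing and concave, and it vanishes at $0$. Therefore
$$\binom{n+k}k\le(n+1)^l\binom{n+j-1}{j-1}\le(n+1)^l\kappa(g)^{(1+\epsilon)n}.$$
By (8.1),
$$N\le(g+n)^{O_\epsilon(1)}\kappa(g)^{(1+\epsilon)n}.\tag{8.3}$$

**The first bound.** Let $\rho\le g^{3/2-\epsilon}$. By (8.3) we may assume that $g$ is large in terms of $\epsilon$. Split each window into $O(1/\epsilon)$ parts whose norms differ by a factor of at most $g^{\epsilon/2}$. For $s=g^{\epsilon/2-1}$ we have $sn^{2/3}\le2g^{-\epsilon/6}\le1/6$. Lemma 6.1 gives $\#W_j\ll n/\epsilon$. By (8.2),
$$N\ll_\epsilon(g+n)^2/g\ll g+\rho^2/g.$$

The case $\epsilon=1/10$ of this bound implies the other two bounds when $\rho\le g^{7/5}$. From now on we assume $\rho>g^{7/5}$.

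**The third bound.** We have $g+n\ll(\rho/g)^{7/2}$, so it follows from (8.3).

**The second bound.** Since $u_g\le1/(3g^2)$, we have
$$\log\kappa(g)\le\frac{\log(9g^2)}{3g^2}\le\frac{1.8\log g}{g^2}.$$
For bounded $g$, the claim thus follows from (8.3) with $\epsilon=1/2$. So assume that $g$ is large.

Suppose $n\le g^2/c_3$. By Lemma 6.2 with $j=l=1$ and $s=2/g$, each dyadic interval contains the norms of $O(n^{3/2})$ points of $\Sigma'$. Hence $\#W_j\ll n^{3/2}\log g$. As $n^{3/2}\ge g^{2.1}$, the estimate (8.2) gives
$$N\ll n^{5/2}g^{-1}\log g\ll g\,(n/g)^4 .$$

Finally, suppose that $\theta=n/g^2$ exceeds $1/c_3$. Apply Lemma 6.2 with $l=1$, $j=k=\lceil1.2\theta\rceil$, $\eta=1/100$ and $s=(1+\eta)/g$. For large $g$ we have $\lambda\ge1.05/g$, and
$$\binom{n+k}k\le\bigl(e(1+n/k)\bigr)^k\le(3g^2)^{1+1.2\theta}.$$
Thus $M_\eta\ll g^{3+2.5\theta}$. By (8.1),
$$N\ll\theta\log(\theta g^2)\,g^{5+2.5\theta}\ll g^{5+3\theta}\ll g\,(1+\rho/g)^4g^{3\rho/g^2}.$$
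This completes the proof. ∎

**Remark 8.1.** Let $\rho\le g^{3/2-\epsilon}$ and $A\ge1$. The points with $|x|^2\le g^A\Omega$ occupy $O(A)$ windows, apart from $O(g)$ exceptions. So their number is $O_{A,\epsilon}(g+\rho)$, which is the optimal order. Our argument does not give this bound for all points, because Theorem 1.3 needs about $\rho/g$ separated windows before it restricts the rank.
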